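\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\m}{\mathbf m}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic stability on the line of ground states of the pure power NLS without a Fermi Golden Rule hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ground states of the pure power nonlinear Schr\"odinger equation on the line are asymptotically stable in $H^1$, under perturbations with no symmetry, for every exponent $p\in[13/7,3+\sqrt3)\setminus\{3\}$, and for every $p\in[3+\sqrt3,5)$ outside a set which accumulates only at $5$. For even perturbations $13/7$ can be lowered to $8/5$. No spectral or numerical hypothesis is made, and the Fermi Golden Rule constants are allowed to vanish. The reason is that an excited internal mode creates zeros in the tail of the soliton, and these zeros radiate unless $p$ is an odd integer.
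\end{abstract}

\section{Introduction}

Let $1<p<5$. The focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu+\partial_x^2u=-f(u),\qquad f(u)=|u|^{p-1}u,
\end{equation}
is globally well posed in $H^1(\R)$. It conserves the energy, the mass $\mathbf Q(u)=\int|u|^2$ and the momentum $\mathbf P(u)=\Im\int\bar u\,\partial_xu$. Its ground states are the solutions $e^{\im\omega t}\phi_\omega$, where
\[
\phi_\omega(x)=\omega^{\frac1{p-1}}\phi(\sqrt\omega x),\qquad
\phi(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\sech^{\frac2{p-1}}\Big(\frac{p-1}2x\Big).
\]
Their orbital stability is due to Cazenave and Lions \cite{CL} and Weinstein \cite{W1}.

\begin{theorem}[Orbital stability]\label{orb}
Given $\omega_0,\epsilon>0$ there is $\delta>0$ such that $\|u(0)-\phi_{\omega_0}\|_{H^1}<\delta$ implies
$\inf_{\vartheta,D}\|u(t)-e^{\im\vartheta}\phi_{\omega_0}(\cdot-D)\|_{H^1}<\epsilon$ for all $t\in\R$.
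\end{theorem}

The linearization of \eqref{nls} at $e^{\im t}\phi$ is the system $\partial_tr_1=L_-r_2$, $\partial_tr_2=-L_+r_1$, with
\[
L_+=-\partial_x^2+1-p\phi^{p-1},\qquad L_-=-\partial_x^2+1-\phi^{p-1}.
\]
In the cases considered here it has exactly one pair of nonzero eigenvalues $\pm\im\lambda(p)$, and $0<\lambda(p)<1$; see Proposition \ref{spec}. The corresponding oscillation is the \emph{internal mode}.

We have to exclude some arithmetic coincidences. Let $\Lambda$ be the set of $\lambda\in(0,1)$ such that either $1/\lambda$ is an integer, or
\begin{equation}\label{tie}
\frac{1-\sqrt{1-n\lambda}}{j}=\frac{1-\sqrt{1-n'\lambda}}{j'}
\end{equation}
for some integers $1\le n<n'<1/\lambda$ and $1\le j,j'<2/\lambda$. We will see that $\Lambda$ is a sequence of rational numbers in $(0,1/2]$ tending to $0$. Put $\mathcal E=\{p\in(3,5):\lambda(p)\in\Lambda\}$.

\begin{theorem}\label{main}
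The set $\mathcal E$ is contained in $[3+\sqrt3,5)$ and has no accumulation point other than $5$. Let
\[
p\in[\tfrac{13}7,5)\setminus(\{3\}\cup\mathcal E),\qquad q>\frac{2p}{1-\sqrt{1-\lambda(p)}} .
\]
For all $\omega_0,a,\epsilon>0$ there is $\delta>0$ with the following property. If $u$ solves \eqref{nls} and $\|u(0)-\phi_{\omega_0}\|_{H^1}<\delta$, then there are real $C^1$ functions $\vartheta,D,\omega,v$ of $t$ and constants $\omega_+>0$, $v_+\in\R$ such that
\begin{align}
&u(t,x+D(t))=e^{\im\vartheta(t)}\big(e^{\im v(t)x/2}\phi_{\omega(t)}(x)+\tilde u(t,x)\big),\label{m1}\\
&\int_0^\infty\|e^{-a|x|}\tilde u(t)\|_{H^1}^q\,dt<\epsilon,\qquad
\lim_{t\to+\infty}\|e^{-a|x|}\tilde u(t)\|_{L^2\cap L^\infty}=0,\label{m2}\\
&\lim_{t\to+\infty}\omega(t)=\omega_+,\qquad\lim_{t\to+\infty}v(t)=\lim_{t\to+\infty}\dot D(t)=v_+.\label{m3}
\end{align}
For even solutions the same is true also for every $p\in[\frac85,\frac{13}7)$, with $D=v=0$.
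\end{theorem}

\begin{remark}
The closest results are three papers of Cuccagna and Maeda.
\begin{itemize}
\item In \cite{CM1} they prove asymptotic stability for even solutions and $0<|p-3|\ll1$. They also explain how, relying on numerical information from \cite{Chang}, the proof should extend to those $p>2$ with $\lambda(p)>1/2$ which lie outside an unspecified discrete set.
\item In \cite{CM2} they assume that $\lambda$ is decreasing on $(3,5)$, and treat even solutions for generic $p$ with $1/3<\lambda(p)<1/2$. For $1/4<\lambda(p)<1/3$ the result is conditional on the Fermi Golden Rule. Smaller $\lambda(p)$ are not considered.
\item In \cite{CM3} they treat general solutions for generic $p\le2$ close to $2$, assuming numerical results of \cite{Chang}.
\end{itemize}
Theorem \ref{main} is unconditional. It has no exceptional exponent other than $3$ below $3+\sqrt3\approx4.73$, and it allows arbitrarily small $\lambda(p)$.
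\end{remark}

\begin{remark}
For $p=3$ the conclusion is false, because there are breathers arbitrarily close to $\phi$ in $H^1$; see \cite{CM1}. One would like to know whether $3$ is the only exception in $(1,5)$. We do not settle this. We make no claim for $p\in\mathcal E$, nor for smaller $p$, where further internal modes appear. Numerically the second one appears at $p\approx1.82$, see \cite{Chang,CM3}, to be compared with $13/7\approx1.857$.
\end{remark}

The internal mode does not decay at the linear level. Following Sigal \cite{Sigal}, Buslaev and Perelman \cite{BP} and Soffer and Weinstein \cite{SW}, one expects it to lose energy through its first harmonic which lies in the continuous spectrum. This requires that a certain number, the Fermi Golden Rule (FGR) constant, be nonzero. Martel \cite{Ma2} computed it for small solitons of a cubic--quintic NLS, and Rialland \cite{Ri} and Cuccagna and Maeda \cite{CM1} did so for other equations close to the cubic NLS. Analytic continuation in $p$ gives no information at any prescribed exponent.

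We never decide whether an FGR constant vanishes. The soliton decays like $e^{-|x|}$, whereas an internal mode of amplitude $r$ decays like $re^{-\sqrt{1-\lambda}|x|}$. Their superposition therefore has zeros at a distance of order $L\sim|\log r|$. Since $f$ is singular at $0$, these zeros force arbitrarily high harmonics, with amplitudes which we compute asymptotically. The waves emitted on the two sides of the soliton may cancel at any given harmonic. We show that they cannot cancel at all harmonics of order about $L^2$. This gives a lower bound for the radiation which is a power of $r$, up to a logarithm. The argument is reminiscent of the nonpersistence proofs for the sine-Gordon breather \cite{BMW,De}, which also use infinitely many resonance conditions at once.

The dynamical part of the proof follows the scheme of \cite{CM1}. It combines a refined profile, the virial inequality of Kowalczyk, Martel and Mu\~noz \cite{KMM} (brought to the NLS by Martel \cite{Ma1}), a smoothing estimate for the truncated remainder, and an FGR functional of the type used in \cite{KM,Ma2}. The new ingredients are the profile of Proposition \ref{prof}, which contains an unbounded number of harmonics, and the lower bound on its error.

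\section{Linearization}

By scaling we take $\omega_0=1$. When $p<13/7$ we restrict all operators to even functions, and omit the parameters $D,v$ and the odd generators of the space $\mathcal N$ below.

\begin{notation}
We use the following conventions.
\begin{enumerate}
\item $b=(p-1)/2$ and $s=\sech^2(bx)$. A prime on a function of $x$ denotes $\partial_x$.
\item $\langle g,h\rangle=\Re\int g\bar h$ for complex functions. For vectors $w=(w_+,w_-)$ we use the bilinear form $(w,\tilde w)=\int w_+\tilde w_++w_-\tilde w_-$ and the matrix $\sigma_3=\operatorname{diag}(1,-1)$.
\item $L^2_c$ and $H^2_c$ are the spaces of $h$ with $\cosh(cx)h$ in $L^2$ and $H^2$ respectively.
\item $\chi$ is smooth and even, $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and $\chi_A=\chi(\cdot/A)$.
\item $\kappa_n=\sqrt{1-n\lambda}$ if $n\lambda<1$, and $k_n=\sqrt{n\lambda-1}$ if $n\lambda>1$.
\item $\ve$ is a positive constant which may decrease from line to line.
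\end{enumerate}
\end{notation}

Let $\mathcal A\eta=\eta''-\eta+Df(\phi)\eta$, so that the linearized equation is $\im\partial_t\eta+\mathcal A\eta=0$. For $E\ne0$, the function $w_+e^{-\im Et}+\bar w_-e^{\im Et}$ solves it if and only if $H_Ew=0$, where
\[
H_E=-\partial_x^2+1-E\sigma_3-sV,\qquad V=(1+b)\begin{pmatrix}1+b&b\\b&1+b\end{pmatrix}.
\]
For $E>0$, $E\neq1$, Levinson's theorem gives a basis of solutions of $H_Ew=0$ which behave at $+\infty$ like
\begin{equation}\label{lev}
e^{\pm\sqrt{1-E}\,x}(1,0),\qquad e^{\pm\sqrt{1+E}\,x}(0,1).
\end{equation}

\begin{proposition}\label{spec}
Let $p\in[8/5,5)\setminus\{3\}$, with the above convention for $p<13/7$.
\begin{enumerate}
\item[(i)] There is exactly one $E=\lambda\in(0,1)$ for which $H_E$ has a kernel in $L^2$. The kernel is spanned by a real even function $\xi$, and $(\sigma_3\xi,\xi)>0$.
\item[(ii)] The equation $H_1w=0$ has no nonzero bounded solution.
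\item[(iii)] For $E>0$, $E\ne1$, no nonzero solution of $H_Ew=0$ is $O(e^{-\sqrt{1+E}|x|})$. Hence, by \eqref{lev}, $H_E$ has no kernel in $L^2$ for $E>1$, and $e^{\kappa_1|x|}\xi_+$ has a nonzero limit at infinity.
\item[(iv)] If $p<3+\sqrt3$ then $\lambda>1/2$. The sets $\Lambda$ and $\mathcal E$ have the properties stated in the Introduction.
\end{enumerate}
\end{proposition}

For $p>2$, (i) and the bound in (iv) follow from Chang et al.\ \cite[Theorems 3.7 and 3.8]{Chang}. The absence of embedded eigenvalues is known \cite{KS,CGP}. Statement (ii) was known for $p$ near $3$ \cite{CG} and outside a discrete set \cite{CM2}. We give a complete proof in Section \ref{sec:spec}. From now on $\lambda\notin\Lambda$.

Let $\mathcal N$ be the real span of
\[
\im\phi,\quad\partial_\omega\phi_\omega|_{\omega=1},\quad\phi',\quad\im x\phi,\quad\xi_++\xi_-,\quad\im(\xi_+-\xi_-).
\]
The first four functions span the generalized kernel \cite{W2}, and $\im\mathcal A\mathcal N\subset\mathcal N$. The form $\langle\im\,\cdot,\cdot\rangle$ is nondegenerate on $\mathcal N$, since $\langle\phi,\partial_\omega\phi_\omega\rangle$, $\langle\phi',x\phi\rangle$ and $(\sigma_3\xi,\xi)$ are nonzero. We denote these generators by $\psi_j$ and set $\vec\psi_j=(\psi_j,\bar\psi_j)$. The next two statements are proved in Section \ref{sec:res}.

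\begin{proposition}\label{res}
For $\mu>0$ small, all $E\in\R$ and all compactly supported $w\in H^2(\R,\C^2)$,
\[
\|e^{-\mu|x|}w\|_{L^2}\le C_\mu\Big(\|H_Ew\|_{L^1}+\sum_j|(\sigma_3w,\vec\psi_j)|\Big).
\]
\end{proposition}

\begin{lemma}\label{solv}
\begin{enumerate}
\item[(i)] For each integer $n>1/\lambda$ the bounded even solutions of $H_{n\lambda}g=0$ form a line. It has a real generator $g_n$ such that, uniformly in $n$,
\[
\|g_n\|_{L^\infty}+n^{-1/2}\|g_n'\|_{L^\infty}\lesssim1,\qquad(\chi g_n,g_n)\sim1,
\]
and, uniformly for large $n$,
\begin{equation}\label{gasy}
g_n=(\cos k_nx+d_n\sin k_n|x|,\,0)+O(e^{-\ve|x|}),\qquad d_n\to0.
\end{equation}
\item[(ii)] Let $c>0$ be small, $n\ge1$, and let $G\in L^2_c$ be even. Assume $(G,\xi)=0$ if $n=1$, and $(G,g_n)=0$ if $n>1/\lambda$. Then $H_{n\lambda}W=G$ has an even solution, linear in $G$, with $\|W\|_{H^2_c}\le C_c\,n\|G\|_{L^2_c}$. Also $L_+:H^2_c\to L^2_c$ is invertible on even functions.
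\end{enumerate}
\end{lemma}

\section{Refined profile, modulation and proof of Theorem \ref{main}}

We write the amplitude of the internal mode as $z=re^{-\im\theta}$. In the next statement, which is proved in Sections \ref{sec:prof} and \ref{sec:low}, limits are taken as $r\to0$, uniformly in $\theta$.

\begin{proposition}[Refined profile]\label{prof}
There are $c>0$, $\beta\in(1,p/(1-\kappa_1)]$ and, for small $z$, even functions $\Phi[z]$, $g[z]$ and a real continuous $\Omega(r)$ with the following properties.
\begin{enumerate}
\item[(i)] The map $z\mapsto\Phi[z]\in H^2_c$ is $C^1$, with $\Phi[0]=\phi$ and $D_z\Phi[0]z=z\xi_++\bar z\xi_-$. Moreover $\Omega(0)=\lambda$.
\item[(ii)] The map $z\mapsto g[z]\in L^\infty$ is $C^1$, and it is given by a finite sum with real coefficients,
\begin{equation}\label{defg}
g[z]=\sum_{n>1/\lambda}\gamma_n(r)\big(g_{n,+}e^{-\im n\theta}+g_{n,-}e^{\im n\theta}\big).
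\end{equation}
The quantity $\rho(r)=(\sum\gamma_n(r)^2)^{1/2}$ satisfies
\begin{equation}\label{lower}
\rho(r)\gtrsim r^\beta|\log r|^{-2p-4}.
\end{equation}
\item[(iii)] The error $\mathcal R[z]=\im\Omega\partial_\theta\Phi+\Phi''-\Phi+f(\Phi)$ satisfies $\|\mathcal R-\chi g\|_{L^2_c}=o(\rho)$.
\item[(iv)] We have $\rho+\|g\|_{W^{1,\infty}}+\|\nabla_zg\|_{L^\infty}\to0$ and
\[
|\Omega-\lambda|\,\|\partial_\theta g\|_{L^\infty}+\|g\|_{L^\infty}\|\nabla_zg\|_{L^\infty}=o(\rho).
\]
\end{enumerate}
\end{proposition}

Thus the error of the profile is, to leading order, a truncation of a solution $g$ of the linearized equation: $\im\lambda\partial_\theta g+\mathcal Ag=0$.

We now fix a large $A$ and then take $\delta$ small. In the rest of this section and in Sections \ref{sec:mod}--\ref{sec:sm}, implicit constants do not depend on $A$, $\delta$ or time. The symbol $o(1)$ denotes a quantity which tends to $0$ as $\delta\to0$ \emph{for fixed $A$}, uniformly in time.

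Let $\mathcal Th(x)=\omega^{1/(p-1)}e^{\im vx/2}h(\sqrt\omega x)$ and $\Psi=\mathcal T\Phi[z]$. By Theorem \ref{orb}, the implicit function theorem and the nondegeneracy on $\mathcal N$, there are $C^1$ functions $\vartheta,D,\omega,v,z$ of $t\in\R$ such that
\begin{equation}\label{ansatz}
u(t,x+D)=e^{\im\vartheta}(\Psi+\eta),\qquad\langle\im\eta,\psi\rangle=0\ \text{ for all }\psi\in\mathcal N,
\end{equation}
and $|\omega-1|+|v|+|z|+\|\eta\|_{H^1}=o(1)$. Set
\begin{align*}
\m&=\big(\dot\vartheta-\omega-v^2/4,\ \dot D-v,\ \dot\omega,\ \dot v,\ \dot z+\im\omega\Omega z\big),\\
Y\m&=\m_1\im\Psi-\m_2\Psi'+\m_3\partial_\omega\Psi+\m_4\partial_v\Psi+D_z\Psi\,\m_5 .
\end{align*}
At $(\omega,v,z)=(1,0,0)$ the map $Y$ is an isomorphism $Y_0$ onto $\mathcal N$. A direct computation gives
\begin{equation}\label{defF}
\im\partial_t\Psi+\Psi''-\dot\vartheta\Psi-\im\dot D\Psi'+f(\Psi)=F:=\omega\mathcal T\mathcal R+\im Y\m,
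\end{equation}
and therefore
\begin{equation}\label{eta}
\im\partial_t\eta+\eta''-\dot\vartheta\eta-\im\dot D\eta'+f(\Psi+\eta)-f(\Psi)=-F.
\end{equation}
Fix $\mu>0$ much smaller than $c$, $b$ and $\kappa_1$, and define
\begin{gather*}
\|\eta\|_\loc=\|e^{-\mu|x|}\eta\|_{L^2},\qquad
\|\eta\|_{\Sigma_A}=\|e^{-2|x|/A}\eta'\|_{L^2}+A^{-1}\|e^{-2|x|/A}\eta\|_{L^2},\\
h(z)=\|\chi^{1/2}g[z]\|_{L^2},\qquad R=\rho(|z|)+h(z).
\end{gather*}
Note that $\|\mathcal R\|_{L^2_c}\lesssim R=o(1)$ and $\|\eta\|_\loc\lesssim A\|\eta\|_{\Sigma_A}$. Let $I=[0,T]$, with $T>0$ arbitrary.

\begin{proposition}\label{mod}
We have
\begin{gather}
|\m|\lesssim R+o(1)\|\eta\|_\loc,\label{mod1}\\
\Big|\frac d{dt}\mathbf Q(\eta)\Big|+\Big|\frac d{dt}\mathbf P(\eta)\Big|\lesssim R^2+\|\eta\|_\loc^2+\|\eta\|_{\Sigma_A}^2.\label{mod2}
\end{gather}
\end{proposition}

\begin{proposition}[FGR estimate]\label{fgr}
$\|R\|_{L^2(I)}\lesssim o(1)+A^{-1/4}\|\eta\|_{L^2(I,\Sigma_A)}$.
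\end{proposition}

\begin{proposition}[Virial inequality]\label{vir}
\[
\|\eta\|_{L^2(I,\Sigma_A)}\lesssim o(1)+\|R\|_{L^2(I)}+\|\eta\|_{L^2(I,\loc)}.
\]
\end{proposition}

\begin{proposition}[Smoothing inequality]\label{sm}
\[
\|\eta\|_{L^2(I,\loc)}\lesssim o(1)+\|R\|_{L^2(I)}+A^{-1/2}\|\eta\|_{L^2(I,\Sigma_A)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The assertion about $\mathcal E$ is Proposition \ref{spec}(iv). All the norms in Propositions \ref{fgr}--\ref{sm} are finite. Taking $A$ large, with $A>2/a$, and letting $T\to\infty$, we obtain
\begin{equation}\label{all}
\|R\|_{L^2(\R_+)}+\|\eta\|_{L^2(\R_+,\Sigma_A)}+\|\eta\|_{L^2(\R_+,\loc)}=o(1).
\end{equation}
Since $q>2\beta>2$, \eqref{lower} gives $\int_0^\infty|z|^qdt=o(1)$. With $\tilde u=\mathcal T(\Phi[z]-\phi)+\eta$ this proves \eqref{m1} and the first part of \eqref{m2}.

The functions $|z|^q$ and $\|\eta\|_\loc^2$ are integrable. Their derivatives are bounded, by \eqref{mod1} and \eqref{eta}. So they tend to $0$. As $\eta$ is bounded in $H^1$, the second part of \eqref{m2} follows.

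For \eqref{m3} we argue as in \cite{CM1}. By \eqref{mod2} and \eqref{all}, $\mathbf Q(\eta)$ and $\mathbf P(\eta)$ converge. Since $\Phi$ is even,
\begin{equation}\label{QP}
\begin{aligned}
\mathbf Q(u)-\mathbf Q(\eta)&=\mathbf Q(\Psi)+O(\|\eta\|_\loc),\\
\mathbf P(u)-\mathbf P(\eta)&=\tfrac v2\mathbf Q(\Psi)+O(\|\eta\|_\loc).
\end{aligned}
\end{equation}
Here $\mathbf Q(\Psi)=\omega^{\frac2{p-1}-\frac12}\mathbf Q(\Phi[z])$, the exponent is nonzero, and $z\to0$. Hence $\omega$ and $v$ converge. Finally $\dot D-v\to0$ by \eqref{mod1}.
\end{proof}

\section{Proof of Proposition \ref{mod}}\label{sec:mod}

We only use that $Df$ is locally H\"older continuous with exponent $\min(1,p-1)$. Write \eqref{eta} as
\begin{equation}\label{eta2}
\begin{gathered}
\im\partial_t\eta+\mathcal A\eta=-F-N,\\
N=(1-\dot\vartheta)\eta-\im\dot D\eta'+f(\Psi+\eta)-f(\Psi)-Df(\phi)\eta.
\end{gathered}
\end{equation}
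Pair this with $\psi\in\mathcal N$. The left side gives $0$, by \eqref{ansatz} and $\im\mathcal A\mathcal N\subset\mathcal N$. After one integration by parts, $|\langle N,\psi\rangle|\lesssim(o(1)+|\m|)\|\eta\|_\loc$. Since $Y=Y_0+o(1)$ and the form $\langle\im\,\cdot,\cdot\rangle$ is nondegenerate on $\mathcal N$, we get \eqref{mod1}. In particular
\begin{equation}\label{Nest}
\m=o(1),\qquad|N|\le o(1)(|\eta|+|\eta'|),\qquad\|F\|_{L^2_{2\mu}}\lesssim R+o(1)\|\eta\|_\loc.
\end{equation}
Next write \eqref{eta} as
\begin{equation}\label{eta3}
\im\partial_t\eta+\eta''-\dot\vartheta\eta-\im\dot D\eta'+f(\eta)=-F_1,
\end{equation}
with $F_1=F+f(\Psi+\eta)-f(\Psi)-f(\eta)$. We have
\[
|F_1-F|=\Big|\int_0^1\big(Df(\Psi+t\eta)-Df(t\eta)\big)\eta\,dt\Big|\lesssim e^{-3\mu|x|}|\eta|,
\]
so that
\begin{equation}\label{F1}
\|F_1\|_{L^2_{2\mu}}\lesssim R+\|\eta\|_\loc.
\end{equation}
By \eqref{eta3}, $\frac d{dt}\mathbf Q(\eta)=2\langle\im F_1,\eta\rangle$ and $\frac d{dt}\mathbf P(\eta)=-2\langle F_1,\eta'\rangle$. This gives \eqref{mod2}.

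These identities, and the virial identity below, are justified by mollifying \eqref{eta3} in $x$. Indeed $\eta\in C(\R,H^1)$ and $f(\eta)+F_1\in C(\R,L^2)$.\qed

\section{The Fermi Golden Rule: proof of Proposition \ref{fgr}}

Since $g$ has many harmonics, its norms are comparable to $\rho$ only after averaging in $\theta$. Let $h_A(z)^2=\int e^{-|x|/A}|g[z]|^2dx$.

\begin{lemma}\label{avg}
With norms in $L^2(I)$ and $\mathsf e=o(1)(1+\|\rho\|\,\|\m\|)$, we have
\[
\|\rho\|^2\lesssim\|h\|^2+\mathsf e,\qquad\|h_A\|^2\lesssim A\|\rho\|^2+\mathsf e.
\]
\end{lemma}

\begin{proof}
Let $G$ be $h^2$ or $h_A^2$, and let $G_0(r)$ be its mean in $\theta$. By Parseval's identity and Lemma \ref{solv}(i), $G_0\sim\rho^2$ in the first case and $G_0\lesssim A\rho^2$ in the second. Put
\[
K(re^{-\im\theta})=\int_0^\theta\big(G(re^{-\im\theta'})-G_0(r)\big)d\theta'.
\]
By Proposition \ref{prof}(iv), $K$ is $C^1$, $K=o(1)$, and $|\nabla K|\lesssim\sup_\theta|\nabla G|\le o(1)\rho$. Moreover
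\[
\frac d{dt}K(z)=\omega\Omega\,(G-G_0)+\nabla K\cdot\m_5 .
\]
Integrate over $I$, and use $G,G_0\ge0$ and $\omega\Omega=\lambda+o(1)$.
\end{proof}

Set $\Gamma=\mathcal Tg[z]$ and $\mathcal J=\langle\im\eta,\chi_A\Gamma\rangle$, so that $\mathcal J=o(1)$. The operator $\mathcal B=\partial_x^2-\dot\vartheta-\im\dot D\partial_x+Df(\mathcal T\phi)$ is symmetric for $\langle\cdot,\cdot\rangle$. By \eqref{eta},
\[
\im\partial_t\eta+\mathcal B\eta=-F-N_1,\qquad|N_1|\le o(1)|\eta|.
\]
The computation which gave \eqref{defF} now gives
\[
\im\partial_t\Gamma+\mathcal B\Gamma=F_2:=\im\omega(\Omega-\lambda)\mathcal T\partial_\theta g+\im Y_\Gamma\m,
\]
where $Y_\Gamma$ is defined like $Y$ with $\Gamma$ in place of $\Psi$. By Proposition \ref{prof}(iv), $|F_2|\le o(1)(\rho+|\m|)$ for $|x|\le2A$. We obtain
\begin{equation}\label{Jdot}
\dot{\mathcal J}=\langle[\mathcal B,\chi_A]\eta,\Gamma\rangle-\langle F+N_1,\chi_A\Gamma\rangle-\langle\chi_A\eta,F_2\rangle.
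\end{equation}
The commutator is supported in $|x|\le2A$, and $\|[\mathcal B,\chi_A]\eta\|_{L^2}\lesssim A^{-1}\|\eta\|_{\Sigma_A}$. Also $\|\Gamma\|_{L^2(|x|\le2A)}\lesssim h_A$.

It remains to examine $F$. The map $\mathcal T$ is $1+o(1)$ times a unitary map. So Proposition \ref{prof}(iii) gives
\[
\langle\omega\mathcal T\mathcal R,\chi_A\Gamma\rangle=(1+o(1))\langle\mathcal R,\chi_{A\sqrt\omega}\,g\rangle=(1+o(1))h^2+o(1)\rho h_A.
\]
The operator $\sigma_3H_0$ is symmetric for $(\sigma_3\cdot,\cdot)$. It has the eigenvalue $n\lambda>1$ on $g_n$, and only the eigenvalues $0,\pm\lambda$ on the span of the $\vec\psi_j$. Hence $(\sigma_3g_n,\vec\psi_j)=0$, and so $\langle\im\psi,g\rangle=0$ for $\psi\in\mathcal N$. Since $\mathcal T^{-1}Y=Y_0+o(1)$ with values in $L^2$, and the elements of $\mathcal N$ decay exponentially,
\[
|\langle\im Y\m,\chi_A\Gamma\rangle|\lesssim A^{-1}|\m|h_A.
\]
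We integrate \eqref{Jdot} and use \eqref{mod1}. With $X=\|\eta\|_{\Sigma_A}$ and norms in $L^2(I)$,
\[
\|h\|^2\lesssim o(1)\big(1+\|X\|^2+\|R\|^2+\|h_A\|^2\big)+A^{-1}(\|X\|+\|R\|)\|h_A\|.
\]
By Lemma \ref{avg}, $\|R\|^2\lesssim o(1)+A^{-1/2}(\|X\|^2+\|R\|^2)$. For $A$ large this proves the proposition.\qed

\section{High energies: proof of Proposition \ref{vir}}

The virial must be computed in a frame moving with the soliton. As \eqref{mod1} does not make $\dot v$ integrable, we use the corrected velocity
\[
\tilde v=2\,\frac{\mathbf P(u)-\mathbf P(\eta)}{\mathbf Q(u)-\mathbf Q(\eta)}.
\]
By \eqref{QP} and Proposition \ref{mod},
\begin{equation}\label{vt}
\tilde v=o(1),\quad|\tilde v-\dot D|\lesssim R+\|\eta\|_\loc,\quad|\dot{\tilde v}|\lesssim R^2+\|\eta\|_\loc^2+\|\eta\|_{\Sigma_A}^2.
\end{equation}
As in \cite{KMM}, let $\zeta=\exp(-|x|(1-\chi(x))/A)$ and $\varphi=\int_0^x\zeta^2$. Set $\tilde\eta=e^{-\im\tilde vx/2}\eta$, $w=\zeta\tilde\eta$, and
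\[
\mathcal I=\Im\int\varphi\,\overline{\tilde\eta}\,\tilde\eta'=\Im\int\varphi\bar\eta\eta'-\frac{\tilde v}2\int\varphi|\eta|^2=o(1).
\]
From \eqref{eta3},
\begin{equation}\label{virid}
\begin{aligned}
\dot{\mathcal I}={}&2\|w'\|_{L^2}^2+\int(\log\zeta)''|w|^2-\frac{p-1}{p+1}\int\zeta^2|\eta|^{p+1}-\frac{\dot{\tilde v}}2\int\varphi|\eta|^2\\
&+(\tilde v-\dot D)\Im\int\bar ww'-\langle e^{-\im\tilde vx/2}F_1,\varphi'\tilde\eta+2\varphi\tilde\eta'\rangle.
\end{aligned}
\end{equation}
We have $|w(x)|\lesssim\|\eta\|_\loc+(1+|x|)^{1/2}\|w'\|_{L^2}$, and so $A^{-1}\|\zeta w\|_{L^2}\lesssim\|\eta\|_\loc+\|w'\|_{L^2}$. Since $|\zeta'|\lesssim\zeta/A$ and $|\tilde v|\le1/A$, it follows that
\begin{equation}\label{coer}
\|\eta\|_{\Sigma_A}\lesssim\|w'\|_{L^2}+\|\eta\|_\loc.
\end{equation}

The second term in \eqref{virid} is $O(\|\eta\|_\loc^2)$, because $(\log\zeta)''$ is bounded and supported in $|x|\le2$. For the third we recall the argument of \cite{KMM}. The integral is comparable to $Z=\int e^{(p-1)|x|/A}|w|^{p+1}$. Integrating by parts on each half-line, and dropping the negative boundary terms at $0$,
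\[
Z\lesssim A\int e^{(p-1)|x|/A}|w|^p|w'|\lesssim A\|\eta\|_{L^\infty}^{(p-1)/2}Z^{1/2}\|w'\|_{L^2}.
\]
So $Z\le o(1)\|w'\|_{L^2}^2$. The fourth term is $o(1)|\dot{\tilde v}|$. By \eqref{vt}, \eqref{F1} and $|\varphi|\le|x|$, the last two terms are bounded by
\[
C(R+\|\eta\|_\loc)(\|w'\|_{L^2}+\|\eta\|_\loc+\|\eta\|_{\Sigma_A}).
\]
Using \eqref{vt} and \eqref{coer} we conclude that $\dot{\mathcal I}\ge\|w'\|_{L^2}^2-C(R^2+\|\eta\|_\loc^2)$. Integrate over $I$ and use \eqref{coer} again.\qed

\section{Low energies: proof of Proposition \ref{sm}}\label{sec:sm}

Let $\varsigma(t)$ equal $1$ on $I$ and vanish outside $[-1,T+1]$, with $|\varsigma|,|\dot\varsigma|\lesssim1$. Put $y=\varsigma\chi_A\eta$. By \eqref{eta2}, $(\im\partial_t+\mathcal A)y=G_1+G_2$, where
\[
G_1=\varsigma\big([\partial_x^2,\chi_A]\eta-\chi_AN\big)+\im\dot\varsigma\chi_A\eta,\qquad G_2=-\varsigma\chi_AF.
\]
Let $w(E)=\int e^{\im Et}(y,\bar y)\,dt$. Then $-H_Ew(E)$ is the corresponding Fourier transform of $(G_1+G_2,\bar G_1+\bar G_2)$. In particular $w(E)$ is in $H^2$ and has compact support, so Proposition \ref{res} applies.

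We bound the $L^1$ norm of the transform of $G_1$ by $CA^{1/2}$ times its $L^2$ norm, and that of $G_2$ by its $L^2_\mu$ norm. Plancherel's theorem then gives
\[
\|y\|_{L^2(\R,\loc)}\lesssim A^{1/2}\|G_1\|_{L^2(\R,L^2)}+\|G_2\|_{L^2(\R,L^2_\mu)}+\sum_j\|\langle\im y,\psi_j\rangle\|_{L^2(\R)}.
\]
The times outside $I$ contribute $o(1)$. For $t\in I$, \eqref{Nest} gives
\[
\|G_1\|_{L^2}\lesssim A^{-1}\|\eta\|_{\Sigma_A},\qquad\|G_2\|_{L^2_\mu}\lesssim R+o(1)\|\eta\|_{\Sigma_A},
\]
and \eqref{ansatz} gives
\[
|\langle\im y,\psi_j\rangle|\lesssim\|(1-\chi_A)\eta\|_\loc\lesssim A^{-1}\|\eta\|_{\Sigma_A}.
\]
The last inequality also bounds $\|\eta-y\|_\loc$, and the proposition follows.\qed

\section{The spectrum of the linearized operator}\label{sec:spec}

We prove Proposition \ref{spec}. Note that $3/10\le b<2$ and $b\neq1$. Let $S=\partial_x+\tanh(bx)$ and
\[
L_2=-\partial_x^2+1-(1-b)s,\qquad L_3=-\partial_x^2+1-(1-b)(1-2b)s.
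\]
We use the following identities of Chang et al.\ \cite[(3.14), (3.24)]{Chang}, which can be checked by expansion:
\[
L_-=S^*S,\qquad L_2=SS^*,\qquad SL_+S^*=S^*L_3S.
\]
They imply $S^2L_+L_-=L_2L_3S^2$ and $(S^*)^2L_3S^2=L_-L_+L_-$. Define
\[
\tilde H_E=-\partial_x^2+1-E\sigma_3-s\tilde V,\qquad\tilde V=(1-b)\begin{pmatrix}1-b&b\\b&1-b\end{pmatrix}.
\]
In the variables $w_1=w_++w_-$ and $w_2=w_+-w_-$, the equation $H_Ew=0$ reads $L_+w_1=Ew_2$, $L_-w_2=Ew_1$. Likewise $\tilde H_Ey=0$ reads $L_2y_1=Ey_2$, $L_3y_2=Ey_1$.

For $E>0$ the formula $y_2=S^2w_2$ defines a bijection between the two four-dimensional spaces of solutions, with inverse $w_2=E^{-4}L_+(S^*)^2L_3y_2$. It preserves parity, boundedness and exponential decay rates. So we may work with $\tilde H_E$. For $\nu>0$ let $Z_\nu=\sech^{\nu/b}(bx)$. Then
\begin{equation}\label{PT}
-Z_\nu''+\nu^2Z_\nu=\nu(\nu+b)sZ_\nu,\qquad\text{hence}\qquad-\partial_x^2+\nu^2\ge\nu(\nu+b)s.
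\end{equation}
In particular, with $t_+=\max(t,0)$,
\begin{equation}\label{L23}
L_2\ge1-(1-b)_+^2>0,\qquad L_3\ge1-(1-2b)_+^2-(b-1)_+^2>0.
\end{equation}

\begin{proof}[Proof of (i) and (ii)]
Let $q_E$ be the quadratic form of $\tilde H_E$ on real functions. By \eqref{L23}, $q_0$ is positive definite. Choose $\nu>0$ with $\nu(\nu+b)=(1-b)^2$. Then $q_E(Z_\nu,0)<0$ for $E>1-\nu^2$. For $0\le E<1$ the essential spectrum of the self-adjoint operator $\tilde H_E$ is $[1-E,\infty)$. By continuity of the bottom of the spectrum on even functions, $\tilde H_\lambda$ has an even kernel element for some $\lambda\in(0,1)$.

The form $q_1$ is defined on $\mathcal X=\{y:y'\in L^2,\ y_-\in L^2\}$. We claim that it is positive definite on the hyperplane $\int sy_+=0$. The substitution $t=\tanh(bx)$ leads to the Legendre operator, whose first eigenvalues are $0,2,6$. So on this hyperplane $\int y_+'^2\ge mb^2\int sy_+^2$, with $m=2$ in general and $m=6$ for even functions. By \eqref{PT}, $\int y_-'^2+2y_-^2\ge(2+\sqrt2b)\int sy_-^2$. Hence it suffices that the matrix $\operatorname{diag}(mb^2,2+\sqrt2b)-\tilde V$ be positive definite. Its last entry $1+(2+\sqrt2)b-b^2$ is at least $1.9$ on $[3/10,2]$. So it is enough that
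\[
1.9\,\big(m-(1/b-1)^2\big)>(1-b)^2.
\]
For $m=2$ and $3/7\le b\le1$ this follows from $1.9\cdot\frac29>\frac{16}{49}$. For $m=2$ and $1\le b\le2$ it follows from $1.9\cdot\frac74>1$. For $m=6$ and $3/10\le b\le3/7$ it follows from $1.9\cdot\frac59>\frac{49}{100}$. The claim is proved.

If $y\ne0$ is in the $L^2$ kernel of $\tilde H_E$ with $0<E<1$, then $(\sigma_3y,y)=q_0(y)/E>0$ and $q_1(y,\cdot)=-(1-E)(\sigma_3y,\cdot)$. Kernels with different $E$ are orthogonal for $(\sigma_3\cdot,\cdot)$. If $y$ is a bounded solution of $\tilde H_1y=0$, then $y_-$ and $y'$ decay exponentially, so $y\in\mathcal X$ and $q_1(y,\cdot)=0$. Thus $q_1\le0$ on the direct sum of all these spaces. By the claim this sum has dimension at most one. This proves (ii) and the uniqueness in (i).

Finally $(\sigma_3\xi,\xi)=\lambda^{-1}\langle L_-\xi_2,\xi_2\rangle$. This is positive, because $L_-\ge0$ and $L_-\xi_2=0$ would force $\xi=0$.
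\end{proof}

\begin{proof}[Proof of (iii)]
This is a variant of an argument of Perelman; see \cite[\S9]{KS}. Let $\nu_j=\sqrt{1+E}+2bj$. By \eqref{PT}, the solution with the fastest decay at $+\infty$ is $y=\sum_{j\ge0}y^{(j)}Z_{\nu_j}$, where $y^{(0)}=(0,1)$ and
\[
(\nu_{j+1}^2-1+E\sigma_3)\,y^{(j+1)}=\big(\nu_j(\nu_j+b)-\tilde V\big)y^{(j)}.
\]
The coefficients grow at most polynomially, so the series converges for $x>0$. After changing the sign of $y_+$ if necessary, all entries of the matrix on the right are nonnegative. The matrix on the left is diagonal and positive. Hence all coefficients are nonnegative, and
\[
y_-^{(j+1)}\ge\frac{\nu_j(\nu_j+b)-(1-b)^2}{\nu_{j+1}^2-\nu_0^2}\,y^{(j)}_-=\Big(1-\frac3{2j}+O(j^{-2})\Big)y_-^{(j)},
\]
where the fraction is positive. Thus $y_-^{(j)}\gtrsim j^{-3/2}$. It follows that $y_-(0)>0$ and that, as $x\to0^+$,
\[
-y_-'(x)=\tanh(bx)\sum_j\nu_jy_-^{(j)}Z_{\nu_j}\gtrsim x\sum_{j\ge1}j^{-1/2}s^j\gtrsim1.
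\]
So $y$ is neither odd nor even. The even and odd parts of a solution as in (iii) are multiples of $y$ by \eqref{lev}, and therefore vanish.
\end{proof}

\begin{proof}[Proof of (iv)]
From $L_2y_1=\lambda y_2$ and $L_3y_2=\lambda y_1$ we see that $\lambda^2$ is at least the product of the two bounds in \eqref{L23}. For $3/10\le b\le1/2$ this gives $\lambda^2\ge0.51\cdot0.84>1/4$. For $b\ge1/2$ it gives
\begin{equation}\label{lam}
1>\lambda(p)^2\ge1-(p-3)^2/4.
\end{equation}
So $\lambda>1/2$ for $p<3+\sqrt3$.

Clearly $\Lambda\subset(0,1/2]$. If $\tau$ is the common value in \eqref{tie}, then $n\lambda=j\tau(2-j\tau)$ and $n'\lambda=j'\tau(2-j'\tau)$. Hence $n'j(2-j\tau)=nj'(2-j'\tau)$. This linear equation in $\tau$ is nontrivial because $n\ne n'$. So each quadruple $(n,n',j,j')$ gives at most one $\lambda$, which is rational, and $\Lambda$ accumulates only at $0$.

After rescaling $x$ by $b$, the operator $\tilde H_E$ is analytic in $(b,E)$. At $E=\lambda$ it has the simple isolated eigenvalue $0$, whose derivative in $E$ is a nonzero multiple of $(\sigma_3y,y)$. So $\lambda$ is analytic on $(3,5)$. By \eqref{lam} it is not constant, and it is bounded below away from $p=5$. The assertion about $\mathcal E$ follows.
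\end{proof}

\section{The resolvent of the linearized operator}\label{sec:res}

\begin{proof}[Proof of Proposition \ref{res}]
By exchanging the components we may assume $E\ge0$. If $y$ has compact support, $-y''+\kappa^2y=G$ and $\Re\kappa\ge0$, then integration of a first order equation gives
\begin{equation}\label{first}
|y'+\kappa y|(x)\le\int_x^\infty|G|,\qquad|y'-\kappa y|(x)\le\int_{-\infty}^x|G|.
\end{equation}
In particular $|y'|+|\kappa||y|\le2\|G\|_{L^1}$. We apply this to $w_\pm$, with $\kappa^2=1\mp E$ and $G=H_Ew+sVw$. For large $E$ we get $\|w\|_{L^\infty}\lesssim E^{-1/2}(\|H_Ew\|_{L^1}+\|w\|_{L^\infty})$, which suffices.

Suppose the estimate fails for bounded $E$. Then there are $E_i\to E$ and $w_i$ with $\|e^{-\mu|x|}w_i\|_{L^2}=1$ for which the right side tends to $0$. The corresponding $G_i$ are bounded in $L^1$, so $|w_i'|\lesssim1$ and $|w_i|\lesssim1+|x|$. A subsequence converges in $C^1_\loc$ to some $w\ne0$ with $H_Ew=0$ and $(\sigma_3w,\vec\psi_j)=0$ for all $j$. Moreover $G_i\to sVw$ in $L^1$, so \eqref{first} holds for $w_\pm$ with an exponentially decaying $G$. In all cases $w_-$ is bounded, and hence decays.

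If $E>1$, both roots $\kappa$ are allowed for $w_+$, so $w\in L^2$. This contradicts Proposition \ref{spec}(iii). If $E=1$, then $w_+'$ decays exponentially, so $w$ is bounded. This contradicts (ii). If $E<1$, then $w$ is bounded, hence in $L^2$. By (i), and since $\ker L_+$ and $\ker L_-$ are spanned by $\phi'$ and $\phi$, it is a combination of the $\vec\psi_j$. This contradicts the nondegeneracy on $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{solv}]
Let $E=n\lambda>1$. The even solutions form a plane, and only one of the solutions \eqref{lev} is unbounded. So there is a nonzero bounded even solution. Two even solutions have zero Wronskian. If they are bounded, their oscillating parts at $+\infty$ are therefore proportional, and Proposition \ref{spec}(iii) shows that they are linearly dependent.

For large $n$ we obtain $g_n$ by a Neumann series in $L^\infty$ from
\[
g_n=(\cos k_nx,0)+\operatorname{diag}\Big(-\frac{\sin k_n|x|}{2k_n},\ \frac{e^{-\sqrt{1+E}|x|}}{2\sqrt{1+E}}\Big)*(sVg_n).
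\]
This gives $g_n=(\cos k_nx,0)+O(1/k_n)$, the bound on $g_n'$, and \eqref{gasy} with $d_n=O(1/k_n)$. Only finitely many $n$ remain, so (i) follows.

For (ii), note that $n\lambda\neq1$. For small $c$ the operator $H_E+sV$, which has constant coefficients, is bounded below from $H^2_c$ to $L^2_c$. For the oscillating component this is seen by integrating from $\pm\infty$ on each half-line, as in \eqref{first}. For $E\ge2$ one gets in this way
\[
\|W\|_{L^2_c}\le C_cE^{-1/2}\|(H_E+sV)W\|_{L^2_c}.
\]
The potential is relatively compact, so $H_E$ has closed range. On even functions the range is the annihilator of the even solutions in $L^2_{-c}$. By \eqref{lev} and Proposition \ref{spec}, these are the multiples of $\xi$ if $n=1$, the multiples of $g_n$ if $n>1/\lambda$, and $0$ otherwise. For large $n$ the potential can be absorbed in the last inequality, and the equation then bounds $W''$. The statement on $L_+$ follows in the same way, since its kernel is odd.
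\end{proof}

\section{Construction of the refined profile}\label{sec:prof}

All functions $W(\theta,x)$ in this section are even in $x$ and satisfy $W(-\theta,x)=\overline{W(\theta,x)}$. Equivalently, $W=\sum_{n\in\mathbb Z}W_n(x)e^{-\im n\theta}$ with $W_n$ real and even. This class is preserved by $f$. Write $\mathbf W_n=(W_n,W_{-n})$. The operator $\mathcal K=\im\lambda\partial_\theta+\mathcal A$ acts as $-H_{n\lambda}$ on $\mathbf W_n$ for $n\ge1$, and as $-L_+$ on $W_0$.

\subsection{The polynomial part}

For fixed $x$ the function $f$ is smooth near $\phi(x)>0$, so we can expand to any order. We construct, by induction on $J\ge1$,
\[
P=\phi+\sum_{j=1}^Jr^j\Phi^{(j)},\qquad\Omega_P=\lambda+\sum_{j=1}^{J-1}r^j\Omega_j,
\]
with $\Omega_j\in\R$, and a number $\tau\in[1-\kappa_1,1)$ with $J\tau<p$, such that the following hold.
\begin{enumerate}
\item[(a)] Each $\Phi^{(j)}$ is a trigonometric polynomial in $\theta$ of degree at most $j$, with coefficients in $H^2_c$ for some $c>0$.
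\item[(b)] For fixed $(\theta,x)$, the error $\mathcal S=\im\Omega_P\partial_\theta P+P''-P+f(P)$ is $O(r^{J+1})$.
\item[(c)] We have $\Phi^{(j)}=e^{(j\tau-1)|x|}\big(U^{(j)}(\theta)+O(e^{-\ve|x|})\big)$. Either $U^{(j)}=0$, or $U^{(j)}$ is a real multiple of $e^{-\im n\theta}$ with $1\le n\le j$, $n\lambda<1$ and $1-\kappa_n=j\tau$. At least one $U^{(j)}$ is nonzero.
\end{enumerate}
We use an elementary fact. Suppose that $y$ is even and decays exponentially, and that $y''-(1-n\lambda)y=O(e^{-\nu|x|})$ with $n\in\mathbb Z$. Then $y=Ce^{-\kappa_n|x|}+O(e^{-\nu'|x|})$ for every $\nu'<\nu$, where the first term is absent if $n\lambda>1$.

For $J=1$ take $\Phi^{(1)}=\xi_+e^{-\im\theta}+\xi_-e^{\im\theta}$ and $\tau=1-\kappa_1$. Then (c) follows from this fact and Proposition \ref{spec}(iii).

Assume that stage $J$ has been reached. Let $f^{(j)}$ be the coefficient of $r^j$ in the Taylor series of $f(P)$. It is a trigonometric polynomial of degree at most $j$. Put $X=re^{\tau|x|}$. By (c) and homogeneity,
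\begin{equation}\label{hom}
f(P)=\phi^pf\Big(1+\sum_{j=1}^JX^jB_j\Big),\qquad B_j=\phi^{-1}e^{-j\tau|x|}\Phi^{(j)},
\end{equation}
where $B_j$ and $\partial_\theta B_j$ are bounded. Hence $|f^{(j)}|\lesssim e^{(j\tau-p)|x|}$. Let $G$ be the coefficient of $r^{J+1}$ in $\mathcal S$. It is the sum of $f^{(J+1)}$ and a linear combination of the $\partial_\theta\Phi^{(j)}$ with $j\le J$. We stop in either of two cases.
\begin{enumerate}
\item[(A)] $(J+1)\tau<p$, and $(\mathbf G_n,g_n)\ne0$ for some $n>1/\lambda$.
\item[(B)] $(J+1)\tau\ge p$.
\end{enumerate}
If neither occurs, then $G$ decays exponentially and Lemma \ref{solv} allows us to solve
\[
\mathcal K\Phi^{(J+1)}+\im\Omega_J\partial_\theta\Phi^{(1)}+G=0.
\]
The number $\Omega_J$ is determined by the condition for $n=1$, since $(\sigma_3\xi,\xi)\neq0$. This gives (a) and (b) at stage $J+1$.

To check (c), put $\nu_0=1-(J+1)\tau$. If $\nu_0\le0$, it holds with $U^{(J+1)}=0$. Otherwise each Fourier coefficient $y$ of $\Phi^{(J+1)}$ satisfies
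\[
y''-(1-n\lambda)y=O(e^{-(\nu_0+\ve)|x|})+O\big(s\sup_\theta|\Phi^{(J+1)}|\big).
\]
We apply the fact above repeatedly. Each application improves the decay rate by a fixed amount, until one of two things happens.
\begin{itemize}
\item The rate exceeds $\nu_0$. Then (c) holds with $U^{(J+1)}=0$.
\item We find $\Phi^{(J+1)}=e^{-\kappa_n|x|}(Ce^{-\im n\theta}+O(e^{-\ve|x|}))$ with $C\ne0$ and $\kappa_n\le\nu_0$. Then $1\le n\le J+1$. We replace $\tau$ by $(1-\kappa_n)/(J+1)\ge\tau$. If $\tau$ has increased, the earlier $U^{(j)}$ are replaced by $0$.
\end{itemize}
In both cases (c) and the conditions on $\tau$ hold at stage $J+1$.

Since $\tau\ge1-\kappa_1$, the process stops. From now on $J$, $\tau$, $P$ and $\mathcal S$ refer to the last stage. Case (A) is the usual Fermi Golden Rule, of order $J+1$.

If $U^{(j)}\ne0$ then $j<1/\tau\le1/(1-\kappa_1)<2/\lambda$. Two such indices would give a relation \eqref{tie}. Since $\lambda\notin\Lambda$, \emph{exactly one $U^{(j)}$ is nonzero}.

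\subsection{Size of the error}

Set
\[
L=\tau^{-1}\log(1/r),\qquad y=|x|-L,\qquad\beta=\min(J+1,p/\tau).
\]
Then $X=e^{\tau y}$ and $1<\beta\le p/(1-\kappa_1)$. In case (A) we have $\beta=J+1$, and in case (B) we have $r^\beta=e^{-pL}$. For each fixed $m$,
\begin{align}
&\Big|f(P)-\sum_{j\le m}r^jf^{(j)}\Big|\lesssim e^{-p|x|}e^{(m+1)\tau y}&&\text{if }y\le0,\label{S1}\\
&|f(P)|\lesssim e^{-pL-\ve y},\qquad r^m|f^{(m)}|\lesssim e^{-pL}e^{(m\tau-p)y}&&\text{if }y\ge0.\label{S2}
\end{align}
The same bounds hold after applying $\partial_\theta$ or $r\partial_r$ to the functions inside the absolute values.

Indeed, \eqref{S1} follows from \eqref{hom}: by Taylor's formula when $X$ is small, and from $f\in C^1$ when $X\sim1$. For \eqref{S2} it suffices to show that each term of $P$ is $O(e^{-L-\ve y})$ for $y\ge0$. For $\phi$ and for $j\tau<1$ this follows from (c). For $j\tau\ge1$ it follows from $r^j\le e^{-L}$ and the exponential decay of $\Phi^{(j)}$.

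By (b), $\mathcal S-f(P)+\sum_{j\le J}r^jf^{(j)}$ is a finite sum of multiples of $r^i\partial_\theta\Phi^{(j)}$ with $i>J$. Since $J\tau<p$, we conclude that
\begin{equation}\label{S3}
|\mathcal S|+|\partial_\theta\mathcal S|+|r\partial_r\mathcal S|\lesssim r^\beta e^{-\ve\max(y,0)}.
\end{equation}
The following lemma is the heart of the paper. It is proved in Section \ref{sec:low}.

\begin{lemma}\label{key}
For every small $r$ there is $n$, with $1/\lambda<n\lesssim L^2$, such that
\[
|(\mathbf S_n,g_n)|\gtrsim r^\beta L^{-2p-4},\qquad\text{where }\mathbf S_n=(\mathcal S_n,\mathcal S_{-n}).
\]
\end{lemma}

\subsection{The corrector: proof of Proposition \ref{prof}}

The error $\mathcal S$ may be concentrated near $|x|=L$, out of reach of a virial of fixed scale. We therefore replace it by a source supported near the origin which emits the same radiation.

Let $\alpha=\min(1,p-1,\beta-1)$ and $\ve_1=\alpha/10$. Fix $c\le\tau\ve_1/4$ small enough for (a), \eqref{S3} and Lemma \ref{solv}. By \eqref{S3}, the norms of $\mathcal S$, $\partial_\theta\mathcal S$ and $r\partial_r\mathcal S$ in $L^2_c$ are $O(r^\beta e^{cL})=O(r^{\beta-\ve_1/4})$. Put
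\[
\tilde{\mathcal S}=\sum_n\chi(nr^{\ve_1})\,\mathcal S_ne^{-\im n\theta}.
\]
By the Cauchy--Schwarz inequality and Parseval's identity for $\partial_\theta\mathcal S$,
\begin{equation}\label{trunc}
\|\mathcal S-\tilde{\mathcal S}\|_{L^2_c}\le\sum_{|n|>r^{-\ve_1}}\|\mathcal S_n\|_{L^2_c}\lesssim r^{\ve_1/2}r^{\beta-\ve_1/4}.
\end{equation}
Define
\[
\gamma_n=\frac{(\tilde{\mathbf S}_n,g_n)}{(\chi g_n,g_n)}\quad(n>1/\lambda),\qquad
\tilde\Omega=-\frac{(\tilde{\mathbf S}_1,\xi)}{r(\sigma_3\xi,\xi)},
\]
and define $g$ by \eqref{defg}. Since $L^2\ll r^{-\ve_1}$, Lemma \ref{key} gives \eqref{lower}. With these choices, Lemma \ref{solv} provides a solution $W$ of
\[
\mathcal KW+\im r\tilde\Omega\,\partial_\theta\Phi^{(1)}+\tilde{\mathcal S}=\chi g.
\]
The functions $W$ and $g$ are $C^1$ in $r>0$ and contain only harmonics $|n|\le2r^{-\ve_1}$. The summation over $n$, the bound in Lemma \ref{solv} and the derivative $\partial_\theta$ each cost at most a factor $Cr^{-\ve_1}$. Hence
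\begin{equation}\label{West}
\sum_{\partial\in\{1,\partial_\theta,r\partial_r\}}\big(\|\partial W\|_{H^2_c}+\|\partial g\|_{W^{1,\infty}}\big)+\rho\lesssim r^{\beta-4\ve_1},\qquad|\tilde\Omega|\lesssim r^{\beta-1-\ve_1}.
\end{equation}

Set $\Phi=P+W$ and $\Omega=\Omega_P+\tilde\Omega$. Since $\beta-4\ve_1>1$, the functions $W$, $g$ and $r^j\Phi^{(j)}$ with $j\ge2$ extend to $z=0$ as $C^1$ functions, with zero value and zero differential. This gives (i) and (ii). Also $|\Omega-\lambda|\lesssim r^{\alpha-\ve_1}$, so the two products in (iv) are $O(r^{\beta+2\ve_1})$. By \eqref{lower} this is $o(\rho)$. Finally
\begin{align*}
\mathcal R-\chi g={}&(\mathcal S-\tilde{\mathcal S})+\im\tilde\Omega\,\partial_\theta(P-r\Phi^{(1)})+\im(\Omega-\lambda)\partial_\theta W\\
&+f(P+W)-f(P)-Df(\phi)W.
\end{align*}
The last line is $O(r^\alpha|W|)$, because $|P-\phi|+|W|\lesssim r$. By \eqref{trunc} and \eqref{West}, the whole expression is $O(r^{\beta+\ve_1/4})=o(\rho)$ in $L^2_c$. This is (iii).\qed

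\section{Radiation from the zeros: proof of Lemma \ref{key}}\label{sec:low}

In case (A) we have $(J+1)\tau<p$. Then \eqref{S1} and \eqref{S2} give $r^{-J-1}|\mathcal S|\lesssim e^{-\ve|x|}$. By dominated convergence $r^{-J-1}(\mathbf S_n,g_n)\to(\mathbf G_n,g_n)$, which is nonzero for some fixed $n$. This proves the lemma in case (A).

For case (B) we need the following computation. It is the point where the nonlinearity is required not to be a polynomial.

\begin{lemma}\label{sing}
Let $p>1$ not be an odd integer, and let $0<\nu<1$. For integers $l$ put
\[
h_l(y)=\frac1{2\pi}\int_{-\pi}^\pi e^{-py}f\big(1-e^{\nu y-\im\psi}\big)e^{\im l\psi}\,d\psi.
\]
There is a real $c_*\ne0$ such that, as $l\to+\infty$ and uniformly for $|k|\le l^{3/4}$,
\[
\int_\R h_l(y)e^{\im ky}dy=l^{-p-2}(c_*+o(1)).
\]
\end{lemma}

\begin{proof}
Let $w=e^{\nu y-\im\psi}$. For $y\le-1$ we expand $f(1-w)=(1-w)^{\frac{p+1}2}(1-\bar w)^{\frac{p-1}2}$ by the binomial series, and find $|h_l|\lesssim e^{(l\nu-p)y}$. For $y\ge1$ we use $f(1-w)=-|w|^{p-1}wf(1-1/w)$, and find $|h_l|\lesssim e^{((p+1-l)\nu-p)y}$. So the region $|y|\ge1$ contributes $O(e^{-\ve l})$.

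On the cylinder the function $e^{-py}f(1-w)$ is smooth except at $(y,\psi)=(0,0)$. Near this point it equals $-f(\nu y-\im\psi)\,\Xi(y,\psi)$, with $\Xi$ smooth and $\Xi(0,0)=1$. We localize near this point with a smooth cutoff. The remaining smooth part contributes $O(l^{-m})$ for every $m$.

The function $f$ on $\C=\R^2$ is homogeneous of degree $p$ and smooth away from $0$. Its Fourier transform $\hat f$ is therefore homogeneous of degree $-p-2$ and smooth away from $0$. If $f$ is multiplied by a test function equal to $1$ at the origin, its transform at a large frequency $\zeta$ changes by $O(|\zeta|^{-p-3})$. Since $f$ commutes with rotations, $|\hat f|$ is radial. Hence $\hat f$ vanishes nowhere on $\R^2\setminus\{0\}$: otherwise it would be supported at $0$, and $f$ would be a polynomial.

As $(k,l)/l\to(0,1)$, we obtain the stated formula with some $c_*\ne0$. It is real because $h_l$ is real, as one sees by taking $k=0$.
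\end{proof}

Assume (B), so that $r^\beta=e^{-pL}$. Let $j_*$ be the only index with $U^{(j_*)}\ne0$. Write $U^{(j_*)}=C_1e^{-\im n_*\theta}$ and $\nu=j_*\tau=1-\kappa_{n_*}$. Define $C_0>0$ by $\phi=C_0e^{-|x|}(1+O(e^{-\ve|x|}))$, and $y_0$ by $|C_1|e^{\nu y_0}=C_0$. The model for $P$ near $|x|=L$ is
\[
U(\theta,y)=C_0e^{-y}+C_1e^{(\nu-1)y}e^{-\im n_*\theta}=C_0e^{-y}\big(1\pm e^{\nu(y-y_0)-\im n_*\theta}\big).
\]
It has zeros on the circle $y=y_0$. By (c),
\[
r^j\Phi^{(j)}=e^{-L}e^{(j\tau-1)y}\big(U^{(j)}+O(e^{-\ve|x|})\big).
\]
So for a sufficiently small fixed $\ve_2>0$,
\begin{equation}\label{model}
f(P)=e^{-pL}\big(f(U)+O(e^{-\ve L})\big)\qquad\text{for }|y|\le\ve_2L.
\end{equation}

Let $|n|>J+1$. The functions $P$ and $f^{(j)}$, $j\le J+1$, have no harmonic of order $n$. So $\mathcal S_n=f(P)_n$, and we may use \eqref{S1} with $m=J+1$. Since $(J+2)\tau>p$, this and \eqref{S2} give, uniformly in $n$,
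\begin{equation}\label{tails}
|\mathcal S_n|\lesssim e^{-pL}e^{-\ve|y|},\qquad|f(U)_n|\lesssim e^{-\ve|y|}.
\end{equation}
The second bound is obtained like the first, because $n_*\le j_*$ and $U$ decays as $y\to+\infty$. Combining \eqref{model}, \eqref{tails} and \eqref{gasy}, we find, uniformly for large $n$,
\[
e^{pL}(\mathbf S_n,g_n)=2\int_\R f(U)_n(y)\big(\cos k_n(L+y)+d_n\sin k_n(L+y)\big)dy+O(e^{-\ve L}).
\]
Take $n=ln_*$. Then $f(U)_n(y)=\pm C_0^pe^{-py_0}h_l(y-y_0)$ and $k_n=O(\sqrt l)$. Since $p\in(1,5)\setminus\{3\}$, Lemma \ref{sing} applies. There is thus a constant $C_2\ne0$ such that
\begin{equation}\label{final}
e^{pL}(\mathbf S_n,g_n)=\pm C_2\,l^{-p-2}\big(\cos\Theta_l+o(1)\big)+O(e^{-\ve L}),
\end{equation}
where $\Theta_l=(L+y_0)\sqrt{ln_*\lambda-1}$, and $o(1)\to0$ as $l\to\infty$, uniformly in $L$.

The cosine expresses the interference between the zeros on the two sides of the soliton. Let $l$ run through $[L^2,2L^2]$. Since $n_*\lambda<1$, for large $L$ we have $0<\Theta_{l+1}-\Theta_l\le1$, while the total increase of $\Theta_l$ is of order $L^2$. So some $\Theta_l$ lies within $1/2$ of $\pi\mathbb Z$. For this $l$, \eqref{final} gives $|(\mathbf S_n,g_n)|\gtrsim e^{-pL}L^{-2p-4}$. This proves Lemma \ref{key}, and completes the proof of Theorem \ref{main}.\qed

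\end{document}
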